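\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}

\title[Multiplicity of maps of projective spaces]{Multiplicity of continuous maps of projective spaces of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of two. We show that every continuous map $\R P^m\to\R^n$ sends some $q$ distinct, arbitrarily close points to one point if $m\le n\le\frac{q}{q-1}m-O(\log q\log m)$. This holds for all $m$, also when the Stiefel--Whitney classes vanish, and it is optimal up to the logarithmic term. A similar result holds for complex projective spaces and all prime powers $q$.

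In particular, every continuous map $\R P^m\to\R^m$ has a fiber with at least $cm/\log^2m$ points, and every convex body in $\R^n$ has at least $cn/\log^2 n$ hyperplane sections with a common centroid.
\end{abstract}

\maketitle

\section{Introduction}

We study how many points a continuous map $f:M\to N$ of manifolds has to glue together. In the terminology of Karasev~\cite{kar1}, $q$ distinct points with a common image form a \emph{coincident $q$-tuple}, and the \emph{multiplicity} of $f$ is the supremum of the sizes of such tuples. For compact $M$, the \emph{local multiplicity} of $f$ is at least $q$ if there are coincident $q$-tuples of arbitrarily small diameter.

For $q$ a power of two, Karasev~\cite{kar1} found a characteristic class $s_{q,d}$ that forces coincident $q$-tuples in codimension $d$. He deduced that they exist for every map $\R P^{2^l-2-d}\to\R^{2^l-2}$ with $q(d+1)<2^l-1$. Further criteria were given in~\cite[Theorem~13.1]{kar2} and by Blagojevi\'c and Karasev~\cite{bk}. For $\R P^m$ all of them rest on Stiefel--Whitney classes. So their strength depends on the binary expansion of $m$, and for $m=2^l-1$ they give nothing. Bounds that are nearly sharp in every dimension are known for the immersion problem, which corresponds to $q=2$. They were obtained by Davis~\cite{davis}, following Astey~\cite{astey}, with the help of Brown--Peterson theory.

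Here we prove nearly sharp bounds in every dimension for all $q=2^k$. Section~\ref{generic} recalls the upper bounds, and Section~\ref{results} states the main results, Theorems~\ref{rp} and~\ref{main}. In Section~\ref{spheres} we reduce them to a Borsuk--Ulam problem for a product of spheres. In Sections~\ref{euler} and~\ref{calc} we study its Euler class in Morava $E$-theory of height $k+1$. This theory detects binomial coefficients that are even but not too divisible by $2$. Section~\ref{proof} completes the proof and gives an application to convex bodies.

Two complements follow. In Section~\ref{leading} we give an exact formula for $s_{q,d}$, which was determined in~\cite{kar1} modulo higher classes. In Section~\ref{genus} we estimate the genus of configuration spaces.

\section{Multiplicity of generic smooth maps -- the upper bounds}
\label{generic}

\begin{defn}
Let $K^q(M)\subset M^q$ be the space of ordered $q$-tuples of distinct points, and let $K^q_\varepsilon(M)$ consist of the tuples of diameter less than $\varepsilon$. Let $A_q$ be the permutation representation $\R^q$ of the symmetric group $\Sigma_q$ modulo constant vectors.
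\end{defn}

Let $\dim M=m$. By multijet transversality, the coincident $q$-tuples of a generic smooth map $M\to\R^{m+d}$ form a submanifold of $K^q(M)$ of dimension $qm-(q-1)(m+d)$. So they can be forced only if
\begin{equation}
\label{necessary}
(q-1)d\le m.
\end{equation}
For $d=0$, Gromov~\cite[p.~447]{gromov} showed that a closed $m$-manifold has a map to $\R^m$ of multiplicity at most $4m$.

\section{Local coincident $p^k$-tuples for projective and lens spaces}
\label{results}

We show that for $\R P^m$ the necessary condition~\eqref{necessary} is almost sufficient. Throughout, $m,k\ge1$ and $d\ge0$ are integers.

\begin{thm}
\label{rp}
Let $q=2^k$ and $\ell=\lfloor\log_2m\rfloor+1$. If
$$
(q-1)(d+6k\ell+2)\le m,
$$
then every continuous map $\R P^m\to\R^{m+d}$ has local multiplicity at least $q$.
\end{thm}

For $q=2$ a logarithmic term is unavoidable, since $\R P^m$ with $m=2^l-1$ immerses in $\R^{2m-l}$~\cite{cohen}. We do not know whether it is needed for $q>2$. In the special dimensions of~\cite{kar1} there is no such term, so there the bound of~\cite{kar1} remains slightly better.

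Theorem~\ref{rp} is a case of the next statement. Denote by $C_p\subset\C$ the group of $p$-th roots of unity.

\begin{thm}
\label{main}
Let $p$ be a prime, $q=p^k$ and $\ell=\lfloor\log_pm\rfloor+1$. Let $M$ be one of the following manifolds of real dimension $m$: the space $\R P^m$ (for $p=2$), the lens space $S^m/C_p$ (for odd $m$), or $\C P^{m/2}$ (for even $m$). Suppose that
\begin{equation}
\label{hyp}
(q-1)\bigl(d+2(p+1)k\ell+2\bigr)\le m.
\end{equation}
Then for every $\varepsilon>0$ every continuous $\Sigma_q$-equivariant map $K^q_\varepsilon(M)\to A_q^{m+d}$ has a zero. In particular, every continuous map $f:M\to\R^{m+d}$ has local multiplicity at least $q$.
\end{thm}

The last claim follows by taking the map $(x_1,\ldots,x_q)\mapsto(f(x_1),\ldots,f(x_q))$ modulo the diagonal.

\section{Local multiplicity -- reduction to a product of spheres}
\label{spheres}

Put $a=\lfloor(m+1)/2\rfloor$ for a real projective or lens space, and $a=m/2+1$ for a complex projective space. In all cases
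\begin{equation}
\label{a}
m\le2a\le m+2.
\end{equation}
Let $\sigma:\C^a\setminus0\to M$ be the natural projection (onto $\R P^{2a-1}\subseteq\R P^m$ in the real case). It is invariant under $C_p$, and $\sigma(x)=\sigma(x')$ implies $x'\in\C x$.

We index the points of a $q$-tuple by the group $V=\F_p^k$ with the standard basis $e_1,\ldots,e_k$. Then $V\subseteq\Sigma_q$ acts by translations, and $A_q$ is the space of real functions on $V$ modulo constants. Put $G=C_p\times V$. This group acts on $A_q$ through $V$, and it acts on functions $w:V\to\C^a$ by scalar multiplication and translation. We give these functions the invariant norm $\|w\|^2=\frac1q\sum_g|w(g)|^2$.

\begin{defn}
Let $W_0$ be the space of constant functions $V\to\C^a$. For $1\le t\le k$ let $W_t$ consist of the functions that depend only on the first $t$ coordinates and satisfy $\sum_{r\in\F_p}w(g+re_t)=0$ for all $g$. Let
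$$
X=S(W_0)\times S(W_1)\times\dots\times S(W_k)
$$
be the product of the unit spheres.
\end{defn}

The next lemma combines the nested configurations of~\cite{hung,kar1} with the familiar device of imposing constraints by extra test functions, compare~\cite{bfz}. For $p=2$, such products of spheres were studied in mod $2$ cohomology by Crabb~\cite{crabb}.

\begin{lem}
\label{reduction}
Suppose there is a nowhere zero $\Sigma_q$-map $\phi:K^q_\varepsilon(M)\to A_q^{m+d}$. Then there is a nowhere zero $G$-map $X\to(A_q\otimes\C)^b$, where
\begin{equation}
\label{b}
b=\left\lceil\frac{m+d+k(p-1)+2}{2}\right\rceil.
\end{equation}
\end{lem}

\begin{proof}
To a point $(w_0,\ldots,w_k)\in X$ assign the $k(p-1)$ real functions
$$
\rho_{t,r}(g)=|w_t(g+re_t)-w_t(g)|,\qquad 1\le t\le k,\quad r\in\F_p\setminus0.
$$
Let $X'\subseteq X$ be the compact set where all of them are constant in $g$. If $\rho_{t,r}\equiv0$, then $w_t$ is invariant under $e_t$, so $w_t=0$, which is impossible. Hence there is $\gamma>0$ such that all $\rho_{t,r}\ge\gamma$ on $X'$.

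For a small $\delta>0$ put $x(g)=\sum_{t=0}^k\delta^tw_t(g)$. If $g$ and $g'$ first differ in the $t$-th coordinate, then uniformly on $X'$
$$
|x(g)-x(g')|\ge\gamma\delta^t-O(\delta^{t+1}).
$$
Also $x(g)=w_0+O(\delta)$. So we can fix $\delta$ such that on $X'$ the points $x(g)$ are distinct, $\mathrm{Re}\langle x(g),w_0\rangle>0$, and the set of the points $\sigma(x(g))$ has diameter less than $\varepsilon$.

Let $X''\subseteq X'$ be the closed invariant set where the two functions $|x(g)|$ and $\mathrm{Im}\langle x(g),w_0\rangle$ are constant too. Suppose that $\sigma(x(g))=\sigma(x(g'))$ at a point of $X''$. Then $x(g')=\lambda x(g)$ with $|\lambda|=1$. The numbers $\langle x(g),w_0\rangle$ and $\langle x(g'),w_0\rangle$ have equal absolute values, equal imaginary parts and positive real parts. So they coincide, $\lambda=1$, and $g=g'$.

Thus $(\sigma(x(g)))_{g\in V}$ defines a $G$-map $X''\to K^q_\varepsilon(M)$, where $C_p$ acts trivially on the target. Extend its composition with $\phi$ to a $G$-map $X\to A_q^{m+d}$ by the Tietze theorem and averaging. The $k(p-1)+2$ test functions, taken modulo constants, give $G$-maps $X\to A_q$ whose common zero set is $X''$. All these maps together form a nowhere zero $G$-map $X\to A_q^{m+d+k(p-1)+2}\subseteq(A_q\otimes\C)^b$.
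\end{proof}

We write the character group $\widehat G$ additively. It is an $\F_p$-space of dimension $k+1$. Let $u\in\widehat G$ be the projection to $C_p$. Let $H_t\subset\widehat G$ consist of the characters of $V$ that depend only on the first $t$ coordinates, with $H_0=0$, and put $D_t=H_t\setminus H_{t-1}$. If $L_v$ is the complex line with character $v$, then
\begin{equation}
\label{reps}
W_0=L_u^{\oplus a},\qquad W_t=\bigoplus_{v\in D_t}L_{u+v}^{\oplus a},\qquad A_q\otimes\C=\bigoplus_{v\in H_k\setminus0}L_v.
\end{equation}

\section{The Euler class in Morava $E$-theory}
\label{euler}

Let $\E$ be the Morava $E$-theory of the Honda formal group of height $k+1$ over $\F_p$. We use the following standard facts.

\begin{itemize}
\item $\E$ is a commutative ($E_\infty$) ring spectrum~\cite{gh}. It is $2$-periodic and complex oriented, its odd homotopy groups vanish, and $\Lambda=\pi_0\E$ is a power series ring in $k$ variables over the $p$-adic integers $\Z_p$. We place Thom and Euler classes in degree $0$.
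\item Its formal group law $F$ over $\Lambda$ is the universal deformation of Lubin and Tate~\cite{lt}. The coefficients of the series $[p]_F(z)$ in degrees less than $p^{k+1}$ generate the maximal ideal of $\Lambda$, and the coefficient of $z^{p^{k+1}}$ is a unit.
\end{itemize}

By Weierstrass preparation, $[p]_F(z)$ is a unit multiple of a monic polynomial $\omega(z)$ of degree $p^{k+1}$. Let $R$ be the $\Lambda$-algebra generated by the roots of $\omega$ in an algebraic closure of the fraction field of $\Lambda$. It is a domain finite over $\Lambda$, hence a complete local ring of dimension $k+1$. Its maximal ideal $\fm$ contains the roots.

The roots are simple, because $[p]_F'(z)$ is $p$ times a unit. So under $+_F$ they form a group of order $p^{k+1}$ and exponent $p$. Fix an isomorphism $v\mapsto z_v$ of $\widehat G$ onto this group. For a subset $D\subseteq\widehat G$ put $z(D)=\prod_{v\in D}z_v$. We write $x\sim y$ if $x$ is a unit multiple of $y$. For example, $z_{rv}\sim z_v$ for $r\in\F_p\setminus0$.

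The ring $R$ is Drinfeld's ring of level structures, and the next lemma is due to him~\cite[\S4]{drinfeld}. We recall the proof.

\begin{lem}
\label{regular}
The ring $R$ is regular with residue field $\F_p$. For any basis $v_0,\ldots,v_k$ of $\widehat G$ the elements $z_{v_0},\ldots,z_{v_k}$ generate $\fm$. Moreover, $p\sim z(\widehat G\setminus0)$.
\end{lem}

\begin{proof}
The ideal $(z_{v_0},\ldots,z_{v_k})$ contains all $z_v$. Hence it contains all non-leading coefficients of $\omega(z)=\prod_v(z-z_v)$, and therefore the maximal ideal of $\Lambda$. So the quotient by it is $\F_p$, and $R$ is regular since $\dim R=k+1$. The last claim follows by comparing the linear terms of $[p]_F(z)$ and $\omega(z)$.
\end{proof}

Thus $R$ is factorial, its associated graded ring is the symmetric algebra of $\widehat G$, and the initial form of $z_v$ is $v$ for $v\ne0$. Consider the ideal
$$
I=\bigl(z_u^a,\ z(u+D_1)^a,\ \ldots,\ z(u+D_k)^a\bigr)\subset R.
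$$
A prime ideal containing $I$ contains $z_u$ and, for each $t$, some $z_{u+v_t}$ with $v_t\in D_t$. These $k+1$ characters form a basis of $\widehat G$, so $I$ is $\fm$-primary.

\begin{lem}
\label{member}
If there is a nowhere zero $G$-map $X\to(A_q\otimes\C)^b$, then $z(H_k\setminus0)^b\in I$.
\end{lem}

\begin{proof}
Embed $G\cong C_p^{k+1}$ in the torus $T=(S^1)^{k+1}$ with coordinate characters $\chi_0,\ldots,\chi_k$. Extend the representations~\eqref{reps} to $T$. The function spectrum $\cA=\mathrm{Map}(BT_+,\E)$ is a commutative ring spectrum with no odd homotopy. The ring $\pi_0\cA$ is the power series ring over $\Lambda$ in the Euler classes $e(\chi_i)$. It is regular local of dimension $2k+2$.

Sending $e(\chi_i)$ to $z_{\chi_i|G}$ defines a surjection of $\Lambda$-algebras $\pi_0\cA\to R$. It takes the Euler class of any character $\chi$ of $T$ to $z_{\chi|G}$. Both rings are regular, so the kernel is generated by $k+1$ elements. Hence the preimage $J$ of $I$ has $2k+2$ generators $c_1,\ldots,c_{2k+2}$. Since $J$ is primary to the maximal ideal, they form a regular sequence.

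We work in the homotopy category of $\cA$-modules~\cite[Ch.~V]{ekmm}. Let $\cA/c$ be the cofiber of multiplication by $c$, and put
$$
\cQ=\cA/c_1\wedge_\cA\dots\wedge_\cA\cA/c_{2k+2}.
$$
By regularity $\pi_0\cQ=(\pi_0\cA)/J$. As $c_i$ is not a zero divisor, $\pi_1(\cA/c_i)=0$. So the restriction $[\cA/c_i,\cA/c_i]\to\pi_0(\cA/c_i)$ is injective, and multiplication by $c_i$ on $\cA/c_i$ is null. Consequently, multiplication by any element of $J$ is null on $\cQ$.

For a $T$-space $Z$ put $\cA(Z)=\mathrm{Map}((ET\times_TZ)_+,\E)$. For a complex representation $W$ of $T$, the Thom isomorphism gives the Gysin cofiber sequence of $\cA$-modules
$$
\cA(Z)\xrightarrow{\ e(W)\ }\cA(Z)\longrightarrow\cA(Z\times S(W)).
$$
If $e(W)\in J$, then after smashing with $\cQ$ the first map becomes null, so the second one becomes injective on homotopy groups. Now
$$
T\times_GX\cong T/G\times X=\prod_{i=0}^kS(\chi_i^{\otimes p})\times\prod_{t=0}^kS(W_t).
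$$
The Euler classes of the $\chi_i^{\otimes p}$ map to zero in $R$, and those of the $W_t$ map to the generators of $I$. So all of them lie in $J$. Adding one sphere at a time, we see that the map
$$
(\pi_0\cA)/J=\pi_0\cQ\longrightarrow\pi_0\bigl(\cQ\wedge_\cA\cA(T\times_GX)\bigr)
$$
is injective. Hence the kernel of $\pi_0\cA\to\pi_0\cA(T\times_GX)=\E^0(EG\times_GX)$ is contained in $J$.

By assumption, the Euler class of $(A_q\otimes\C)^b$ lies in this kernel. Its image in $R$ is $z(H_k\setminus0)^b$.
\end{proof}

\section{The Euler class of local coincident $q$-tuples -- calculations}
\label{calc}

We first eliminate the formal group law. Define the integer polynomials
$$
\Phi=\prod_{t=1}^k\bigl((Y_0Y_1\cdots Y_{t-1})^{p-1}-Y_t\bigr),\qquad
\Theta=\Phi\cdot(Y_0Y_1\cdots Y_k)^{p-1}.
$$
They are homogeneous of positive degree if we put $\deg Y_0=1$ and $\deg Y_t=(p-1)p^{t-1}$ for $t\ge1$. The next lemma extends to several steps the observation, used in~\cite{astey,davis}, that $x-_Fy$ is a unit multiple of $x-y$.

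\begin{lem}
\label{coord}
There are $y_0,\ldots,y_k\in\fm$ such that
$$
I=(y_0^a,\ldots,y_k^a),\qquad z(H_k\setminus0)\sim\Phi(y),\qquad p\sim\Theta(y).
$$
\end{lem}

\begin{proof}
For $1\le t\le k$ put $U_t=\prod_{r\in\F_p\setminus0}z(ru+H_{t-1})$. We claim that
\begin{equation}
\label{difference}
U_t-z(D_t)\sim z(u+D_t).
\end{equation}
Fix $v\in D_t$. Modulo $z_{u+v}$ we have $z_{ru+v'}\equiv z_{v'-rv}$, and $(r,v')\mapsto v'-rv$ is a bijection $(\F_p\setminus0)\times H_{t-1}\to D_t$. So $z_{u+v}$ divides $U_t-z(D_t)$. The elements $z_{u+v}$, $v\in D_t$, are pairwise non-associate primes, since their initial forms are pairwise non-proportional linear forms. Hence their product divides $U_t-z(D_t)$.

The elements $U_t$, $z(D_t)$ and $z(u+D_t)$ all have $\fm$-adic order $|D_t|$. The initial form of $U_t$ is divisible by $u$, and that of $z(D_t)$ is not. So $U_t-z(D_t)$ has order $|D_t|$ too, and the quotient is a unit. This proves~\eqref{difference}.

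Put $y_0=z_u$, and suppose that $y_s\sim z(u+D_s)$ are chosen for $1\le s<t$. Then $y_0\cdots y_{t-1}\sim z(u+H_{t-1})$, so $U_t=\epsilon_t(y_0\cdots y_{t-1})^{p-1}$ for a unit $\epsilon_t$. Put $y_t=\epsilon_t^{-1}(U_t-z(D_t))$. Then $y_t\sim z(u+D_t)$ by~\eqref{difference}, and
$$
z(D_t)=\epsilon_t\bigl((y_0\cdots y_{t-1})^{p-1}-y_t\bigr).
$$
This gives the first two claims. The third follows from Lemma~\ref{regular}, because $z(\widehat G\setminus0)\sim z(H_k\setminus0)\,z(u+H_k)^{p-1}$.
\end{proof}

Now we turn membership in $I$ into a divisibility condition on integers.

\begin{lem}
\label{divisible}
Let $P\in\Z[Y_0,\ldots,Y_k]$ be homogeneous and $P(y)\in I$. Then for every $j\ge0$ the coefficient in $P\Theta^j$ of any monomial with all exponents less than $a$ is divisible by $p^{j+1}$.
\end{lem}

\begin{proof}
Map $\tilde R=\Z_p[[x_0,\ldots,x_k]]$ onto $R$ by sending the $x_i$ to generators of $\fm$. Lift each $y_t$ to $\tilde y_t\in(x_0,\ldots,x_k)$. By Lemma~\ref{coord}, the kernel of $\tilde R\to R$ contains an element $\varpi=p-\epsilon\,\Theta(\tilde y)$, where $\epsilon$ is a unit. Since $\varpi\equiv p$ modulo $(x_0,\ldots,x_k)$, the ring $\tilde R/(\varpi)$ is regular of dimension $k+1$. It is thus a domain of the same dimension as its quotient $R$, and so $\tilde R/(\varpi)=R$.

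The ideal $(p,\tilde y_0,\ldots,\tilde y_k)=(\varpi,\tilde y_0,\ldots,\tilde y_k)$ is primary to the maximal ideal. So $Y_t\mapsto\tilde y_t$ makes $\tilde R$ a finite module over $\Z_p[[Y_0,\ldots,Y_k]]$. This module is free, both rings being regular of dimension $k+2$. Therefore
$$
\tilde B=\tilde R/(\tilde y_0^a,\ldots,\tilde y_k^a)\quad\text{is free over}\quad B=\Z_p[Y_0,\ldots,Y_k]/(Y_0^a,\ldots,Y_k^a).
$$
In particular, $B\subseteq\tilde B$ and $\tilde B$ has no $p$-torsion. We have to show that $P\Theta^j\in p^{j+1}B$ for all $j$.

By assumption $P=(p-\epsilon\Theta)h$ for some $h\in\tilde B$. Since $\Theta$ is nilpotent in $B$, in $\tilde B[1/p]$ we have the finite sum
$$
h=\sum_{j\ge0}p^{-j-1}\epsilon^jP\Theta^j.
$$
Let $\nu\ge0$ be the least integer such that all $P_j=p^{\nu-j-1}P\Theta^j$ lie in $B$. Suppose that $\nu>0$. Then $\sum_j\epsilon^jP_j=p^\nu h\in p\tilde B$, and by minimality some $P_j$ is not in $pB$. Let $i$ be the first such index.

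The $P_j$ are homogeneous, and their degrees strictly increase with $j$. Let $\mathfrak a\subset B$ be the ideal generated by $p$ and all homogeneous elements of degree greater than $\deg P_i$. It contains every $P_j$ with $j\ne i$, so $\epsilon^iP_i\in\mathfrak a\tilde B$. By faithful flatness $P_i\in\mathfrak a\tilde B\cap B=\mathfrak a$, and by homogeneity $P_i\in pB$. This contradiction shows that $\nu=0$.
\end{proof}

\section{Proof of Theorem~\ref{main} and some corollaries}
\label{proof}

Assume that there is a nowhere zero equivariant map $K^q_\varepsilon(M)\to A_q^{m+d}$, and let $b$ be given by~\eqref{b}. By Lemmas~\ref{reduction}, \ref{member} and~\ref{coord} we have $\Phi(y)^b\in I$. We will contradict Lemma~\ref{divisible} for $P=\Phi^b$. Put
$$
j=k(\ell-1),\qquad N=b+j,\qquad\Delta=b+pj-a+1.
$$
By~\eqref{a} and~\eqref{b} we have $b>a$ and $0<2\Delta\le d+k(p-1)+5+2pj$. Since $k(p+3)\ge5$, it follows that
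$$
2\Delta+2j+2\le d+2(p+1)k\ell+7-k(p+3)\le d+2(p+1)k\ell+2.
$$
So $(q-1)(2\Delta+2j+2)\le m\le2a$ by~\eqref{hyp}, and therefore
\begin{equation}
\label{room}
(q-1)\Delta+(p-1)j\le a-1.
\end{equation}

Expand $\Phi^b\Theta^j=\Phi^N(Y_0\cdots Y_k)^{(p-1)j}$ by the binomial theorem, taking the term $(Y_0\cdots Y_{t-1})^{p-1}$ exactly $i_t$ times from the $t$-th factor of $\Phi^N$. The resulting monomial has coefficient $\pm\prod_t\binom N{i_t}$. Its exponents are
\begin{align*}
&(p-1)(j+i_1+\dots+i_k)&&\text{at }Y_0,\\
&a-1+\Delta-i_t+(p-1)(i_{t+1}+\dots+i_k)&&\text{at }Y_t,\quad 1\le t\le k.
\end{align*}
The exponents determine $i_k,i_{k-1},\ldots,i_1$ in turn, so different choices give different monomials.

Choose $i_t=p^{k-t}\Delta$. This is allowed, since $i_t\le(q-1)\Delta<a<N$. The exponents at $Y_1,\ldots,Y_k$ become $a-1$. The exponent at $Y_0$ becomes the left side of~\eqref{room}, so it is also less than $a$. Finally,
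$$
N\le a-1+\Delta\le2a-2\le m<p^\ell.
$$
By Kummer's theorem, the $p$-adic valuation of $\binom N{i_t}$ is the number of carries in the base $p$ addition of $i_t$ and $N-i_t$, which is at most $\ell-1$. So our coefficient has valuation at most $k(\ell-1)=j$. This contradicts Lemma~\ref{divisible}, and Theorems~\ref{main} and~\ref{rp} are proved.\qed

\medskip
Blagojevi\'c and Karasev~\cite[Question~1.9]{bk} asked for the least $n$ such that a given manifold has a continuous map to $\R^n$ of local multiplicity less than $q$. Theorem~\ref{main} and~\eqref{necessary} give an asymptotic answer.

\begin{cor}
Fix a prime power $q$. For the manifolds of Theorem~\ref{main} this least $n$ equals $\frac q{q-1}m+O(\log m)$ as $m\to\infty$.
\end{cor}

We may also let $q$ grow with $m$.

\begin{cor}
\label{mult}
Let $\ell=\lfloor\log_2m\rfloor+1$. Every continuous map $\R P^m\to\R^{m+d}$ has local multiplicity greater than
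$$
\frac m{2d+12\ell^2}.
$$
\end{cor}

\begin{proof}
Let $q=2^k$, $k\ge0$, be the largest power of two with $q-1\le m/(d+6\ell^2)$. Then $2q>m/(d+6\ell^2)$, and for $k=0$ there is nothing more to prove. If $k\ge1$, then $q\le m$, so $k\le\ell-1$ and $6k\ell+2\le6\ell^2$. Now apply Theorem~\ref{rp}.
\end{proof}

By Section~\ref{generic}, this bound is optimal up to a constant factor for $\ell^2\le d\le m$, and up to a factor $O(\log^2m)$ for smaller $d$.

Gr\"unbaum asked whether every convex body in $\R^n$ has $n+1$ hyperplane sections with a common centroid, see~\cite{ptw}. For $n=2^l-2$ there are $n/2+1$ such sections~\cite{bk}. The earlier bounds known to us that hold for all $n\ge3$ are four~\cite{ptw} and five~\cite{jz}. We do not settle the question, but the reduction from~\cite[Theorem~1.14]{bk} now gives an almost linear bound in all dimensions.

\begin{cor}
Let $K\subset\R^n$ be a convex body, $n\ge2$, and let $\ell=\lfloor\log_2(n-1)\rfloor+1$. Then some interior point of $K$ is the centroid of more than $(n-1)/(12\ell^2+2)$ distinct hyperplane sections of $K$.
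\end{cor}

\begin{proof}
The hyperplanes $H$ through a fixed interior point of $K$ form $\R P^{n-1}$. The centroid of $K\cap H$ lies in the interior of $K$ and depends continuously on $H$. Apply Corollary~\ref{mult} with $m=n-1$ and $d=1$.
\end{proof}

\section{The leading characteristic class of coincident $2^k$-tuples}
\label{leading}

In this section the coefficients are $\F_2$ and $q$ is a power of two. Let $\xi$ and $\eta$ be real vector bundles over a closed manifold $M$ with $\dim\eta-\dim\xi=d$, and put $w_i=w_i(\eta-\xi)$.

We recall the class of~\cite{kar1}. Put $Z_1=M$ and $\alpha_1=0$, and let
$$
Z_{2q}=(S(\xi)\times_MZ_q\times_MZ_q)/C_2,
$$
where $C_2$ acts antipodally on the sphere bundle and interchanges the other two factors. Let $\gamma$ be the canonical line bundle over the projectivization $P(\xi)$. Over $Z_{2q}$ put $\alpha_{2q}=\gamma\oplus\alpha'_q$, where $\alpha'_q$ is formed from the two interchanged copies of $\alpha_q$. Then $s_{q,d}$ is the Gysin image in $H^{(q-1)(d+1)}(M)$ of the Euler class $e(\alpha_q\otimes\eta)$.

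By~\cite[Theorem~1]{kar1}, $s_{q,d}\equiv w_{d+1}^{q-1}$ modulo $w_{d+2},w_{d+3},\ldots$. The exact value is obtained by the method of external squares of~\cite{hung,kar2}. For projective spaces the corresponding binomial coefficients appear in~\cite[Theorem~13.1]{kar2}.

\begin{thm}
We have $s_{1,d}=1$ and $s_{2q,d}=\sum_iw_{q(d+1)-i}\Sq^is_{q,d}$. Equivalently, if $U$ is the Thom class of a bundle stably equivalent to $\eta-\xi$, then
$$
s_{2^k,d}\,U=\Sq^{2^{k-1}(d+1)}\cdots\Sq^{2(d+1)}\Sq^{d+1}U.
$$
\end{thm}

\begin{proof}
For a closed manifold $Z$ put $DZ=S^N\times_{C_2}(Z\times Z)$ with $N$ large. The external square $\mathcal P:H^r(Z)\to H^{2r}(DZ)$ is natural and multiplicative, and it takes the Thom class of a bundle $\zeta$ to that of $D\zeta$. Hence it commutes with Euler classes and Gysin maps. The restriction of $\mathcal Py$ to $\R P^N\times Z$ is $\sum_ix^{r-i}\Sq^iy$, where $x$ generates $H^1(\R P^N)$; see~\cite[Ch.~VII]{se}.

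The bundle $Z_{2q}\to P(\xi)$ is the pullback of $DZ_q\to DM$ along the map $P(\xi)\to\R P^N\times M\subset DM$ whose first component classifies $\gamma$. Under this identification $\alpha'_q\otimes\eta$ is the pullback of $D(\alpha_q\otimes\eta)$. So the Gysin image of $e(\alpha_{2q}\otimes\eta)$ in $H^*(P(\xi))$ is
$$
e(\gamma\otimes\eta)\sum_ix^{r-i}\Sq^is_{q,d},\qquad r=(q-1)(d+1).
$$
The Gysin map of $P(\xi)\to M$ takes $x^t$ to $w_{t-\dim\xi+1}(-\xi)$. Therefore it takes $x^te(\gamma\otimes\eta)$ to $w_{d+1+t}$, which gives the recursion. The second formula follows by the Cartan formula and $\Sq^iU=w_iU$.
\end{proof}

For example, $s_{4,1}=w_2w_4+w_3(w_1w_2+w_3)+w_2^3$, in agreement with~\cite{kar1}.

\section{Estimating the genus of configuration spaces}
\label{genus}

The \emph{genus} $g(K)$ of a free $\Sigma_q$-space $K$ is the least number of invariant open sets that cover $K$ and admit equivariant maps to $\Sigma_q$. It is at most the Lyusternik--Schnirelmann category of $K/\Sigma_q$. A paracompact space of genus $g$ maps equivariantly to the join of $g$ copies of $\Sigma_q$~\cite{schwarz}. In~\cite{kar1} the genus of $K^q(\R P^m)$ was estimated for special $m$. Theorem~\ref{main} treats all large $m$.

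\begin{cor}
Under the assumptions of Theorem~\ref{main},
$$
(q-1)(m+d)+1\le g(K^q(M))\le\cat K^q(M)/\Sigma_q\le qm+1.
$$
In particular, for fixed $q$ both the genus and the category equal $qm+O(\log m)$.
\end{cor}

\begin{proof}
The upper bound holds because $K^q(M)/\Sigma_q$ is a connected manifold of dimension $qm$. Suppose that $g\le(q-1)(m+d)$. Then the join of $g$ copies of $\Sigma_q$ is a free complex whose dimension does not exceed that of the sphere $S(A_q^{m+d})$. So it maps equivariantly to this sphere, and so does $K^q(M)$. This contradicts Theorem~\ref{main}. For the last claim take the largest $d$ allowed by~\eqref{hyp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{astey} L.~Astey, Geometric dimension of bundles over real projective spaces, Quart. J. Math. Oxford 31 (1980), 139--155.

\bibitem{bfz} P.V.M.~Blagojevi\'c, F.~Frick, G.M.~Ziegler, Tverberg plus constraints, Bull. London Math. Soc. 46 (2014), 953--967.

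\bibitem{bk} P.V.M.~Blagojevi\'c, R.~Karasev, Local multiplicity of continuous maps between manifolds, arXiv:1603.06723.

\bibitem{cohen} R.L.~Cohen, The immersion conjecture for differentiable manifolds, Ann. of Math. 122 (1985), 237--328.

\bibitem{crabb} M.C.~Crabb, Borsuk--Ulam theorems for elementary abelian 2-groups, arXiv:2201.09564.

\bibitem{davis} D.M.~Davis, A strong non-immersion theorem for real projective spaces, Ann. of Math. 120 (1984), 517--528.

\bibitem{drinfeld} V.G.~Drinfeld, Elliptic modules, Mat. Sbornik 94 (1974), 594--627.

\bibitem{ekmm} A.D.~Elmendorf, I.~Kriz, M.A.~Mandell, J.P.~May, Rings, modules, and algebras in stable homotopy theory, Amer. Math. Soc., 1997.

\bibitem{gh} P.G.~Goerss, M.J.~Hopkins, Moduli spaces of commutative ring spectra, in: Structured ring spectra, Cambridge Univ. Press, 2004, 151--200.

\bibitem{gromov} M.~Gromov, Singularities, expanders and topology of maps. Part 2, Geom. Funct. Anal. 20 (2010), 416--526.

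\bibitem{hung} Nguyen H.V.~Hung, The mod 2 equivariant cohomology algebras of configuration spaces, Pacific J. Math. 143 (1990), 251--286.

\bibitem{jz} X.~Jiao, H.~Zhu, Barycentric cuts at maximal depth and a five-cut theorem, arXiv:2608.01721.

\bibitem{kar1} R.N.~Karasev, Multiplicity of continuous maps between manifolds, arXiv:1002.0660.

\bibitem{kar2} R.N.~Karasev, Regular embeddings of manifolds and topology of configuration spaces, arXiv:1006.0613.

\bibitem{lt} J.~Lubin, J.~Tate, Formal moduli for one-parameter formal Lie groups, Bull. Soc. Math. France 94 (1966), 49--59.

\bibitem{ptw} Z.~Pat\'akov\'a, M.~Tancer, U.~Wagner, Barycentric cuts through a convex body, arXiv:2003.13536.

\bibitem{schwarz} A.S.~Schwarz, The genus of a fiber space, Amer. Math. Soc. Transl. (2) 55 (1966), 49--140.

\bibitem{se} N.E.~Steenrod, D.B.A.~Epstein, Cohomology operations, Princeton Univ. Press, 1962.

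\end{thebibliography}

\end{document}
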